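\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corb}{Corollary B}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lot}{\otimes^{\mathbb{L}}}
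\newcommand{\coh}{\mathrm{coh}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\thick}{\mathbf{thick}}
\DeclareMathOperator{\loc}{\mathbf{loc}}

\begin{document}

\title{Derived deformations and the contraction of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper subvariety $Z$ of a quasi-projective variety can be contracted to a point, in the category of algebraic spaces, if and only if the complexes supported on $Z$ with vanishing hypercohomology are confined to a fixed infinitesimal neighbourhood of $Z$. There is no restriction on dimension, singularities or characteristic. When the ambient variety is smooth and $\cO_Z$ has no higher cohomology, we give a second criterion in terms of one Koszul dual dga, the derived deformation algebra. If its cohomology is locally finite and bounded above then $Z$ contracts, and the converse holds in the setting of the characteristic zero minimal model program. This establishes, for subvarieties of any dimension, a criterion of the kind conjectured by Brown and Wemyss for rational curves in Calabi--Yau threefolds. The main tool is a Fitting ideal construction which turns a complex into a thickening with ample conormal sheaf.
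\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a quasi-projective scheme over an algebraically closed field $k$. Let $Z\subseteq X$ be a reduced connected proper subscheme of positive dimension, with ideal sheaf $I$. Say that $Z$ \textbf{contracts} if there are a proper morphism $f:X\to Y$ to an algebraic space of finite type and a closed point $y\in Y$ such that $f^{-1}(y)=Z$ as sets and $f$ is an isomorphism over $Y\setminus\{y\}$. On a smooth surface, this happens exactly when the intersection matrix of $Z$ is negative definite \cite{Gra,Art}. In higher dimensions an ample conormal sheaf is still sufficient, but it is far from necessary: a rational curve with normal bundle $\cO(1)\oplus\cO(-3)$ may or may not contract \cite{Lau,BW}.

Donovan and Wemyss discovered that noncommutative deformations see what the normal bundle misses. Given a projective birational morphism $f$ with fibres of dimension at most one and $\R f_*\cO=\cO$, they showed that the deformation algebras of the sheaves $\cO_{C_j}(-1)$ on the components of the fibres recover the locus over which $f$ is not an isomorphism \cite{DW16,DW19}. It is harder to go in the other direction and produce a morphism from the algebra. Brown and Wemyss conjecture that a connected union of smooth rational curves in a Calabi--Yau threefold contracts if and only if its deformation algebra is finite-dimensional \cite[\S1.5]{BW}.

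We show that the principle behind this conjecture holds for subvarieties of every dimension. The relevant property of $\cO_{\PP^1}(-1)$ is that it has no cohomology. Call a complex $A$ of quasi-coherent sheaves \textbf{null} if $\R\Gamma(X,A)\simeq0$. A deformation of a null complex over an Artinian local algebra, commutative or not, is an iterated self-extension, and so is again null. Our first theorem says that the only obstruction to contracting $Z$ is the presence of null complexes which reach arbitrarily far into its formal neighbourhood.

\begin{thma}[\ref{mainA}]
The subscheme $Z$ contracts if and only if there is an integer $N$ such that $I^N$ annihilates the cohomology sheaves of every null complex supported on $Z$.
\end{thma}

Both $X$ and $Z$ may be arbitrarily singular, and the point $y$ need not be a rational singularity.

To obtain a criterion involving a single algebra, suppose that $X$ is smooth and connected, that $Z\neq X$, and that $\R\Gamma(Z,\cO_Z)\simeq k$. For instance, $Z$ could be a complex Fano manifold, a toric variety or a Schubert variety. Let $\cN\subseteq D^b(X)$ be the thick subcategory generated by the bounded coherent null complexes on $Z$ itself. Once $\dim Z>1$, the cohomology sheaves of a null complex need not be null, and one has to use derived deformation theory. By \cite{ELO,Boo}, derived noncommutative deformations are governed by the Koszul dual of a derived endomorphism algebra. Accordingly, choose generators $G$ of $\cN$ and $P$ of $D^b(X)$, and put
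$$E:=\R\End_X(G),\qquad M:=\R\Hom_X(P,G),\qquad \Lambda:=\R\End_E(M).$$
We call $\Lambda$ the \textbf{derived deformation algebra} of $Z$. It is the Koszul dual of $E$, with the finite-dimensional module $M$ in the role of the augmentation. Say that it is \textbf{almost finite} if $H^j(\Lambda)$ is finite-dimensional for all $j$ and vanishes for $j\gg0$.

\begin{thmb}[\ref{suff}, \ref{mainB}]
If $\Lambda$ is almost finite then $Z$ contracts. The converse holds if $k$ has characteristic zero and there is a klt pair $(X,\Delta)$ with $(K_X+\Delta)\cdot C\leq0$ for every curve $C\subseteq Z$.
\end{thmb}

In particular the two conditions are equivalent when $X$ is a complex Calabi--Yau manifold of any dimension. Sometimes $\cN$ is generated by a \textbf{simple-minded collection}, meaning objects $S_1,\ldots,S_r$ with $\Ext^{<0}(S_a,S_b)=0$ and $\dim\Hom(S_a,S_b)=\delta_{ab}$. Such a collection has a classical multi-pointed deformation algebra $A_{\mathrm{def}}$, and the criterion descends to it.

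\begin{corb}[\ref{mainC}]
Suppose that $\cN$ is generated by a simple-minded collection. If $A_{\mathrm{def}}$ is finite-dimensional then $Z$ contracts. The converse holds under the additional hypotheses of Theorem B.
\end{corb}

For a curve one may take $S_j=\cO_{C_j}(-1)$. The case $\dim Z=1$, $\dim X=3$ of Corollary B thus gives the conjecture of Brown and Wemyss for curves of arithmetic genus zero in smooth quasi-projective Calabi--Yau threefolds.

The usual methods for curves rest on tilting bundles and on the vanishing of $H^2$, and neither is available to us. Instead, both theorems go through a construction in \S3. Projecting $\cO(-1)$ away from the null complexes gives a map $K\to\cO(-1)$, where $K$ is built from trivial bundles along $Z$. Our hypotheses say that this map is surjective up to bounded $I$-torsion. If $K$ were a trivial bundle, its image would give an ideal with ample conormal sheaf. In general $K$ has terms of positive degree, and we use the maximal minors of a matrix formed from the map together with a differential of $K$. These generate an ideal with ample conormal sheaf, to which Artin's theorem applies. We prove Theorem A in \S4, Theorem B in \S5, and Corollary B in \S6.

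We now describe the closest earlier work. Jim\'enez gave a contraction criterion for smooth curves in threefolds \cite{Jim}. Rational curves in Calabi--Yau threefolds with finite-dimensional deformation algebra were studied by Hua and Keller \cite{HK}. For a single such curve, \cite{BW} identifies normal bundle $\cO(1)\oplus\cO(-3)$ as the remaining case of the conjecture; see \cite{Wem} for its role in the classification of flops. The null category of a given morphism goes back to Bridgeland \cite{Bri}, and its relation to deformations of curves is developed in \cite{Kaw,BB} and, in the derived setting, in \cite{Boo26}. Donovan and Wemyss also attach noncommutative algebras to certain contractions with larger fibres \cite{DWenh}, but there the contraction is part of the input. The dga $\Lambda$ is an instance of Efimov's completion of a category along a subcategory \cite{Efi10}. Our proof of the converse in Theorem B is related to his localisation theorem \cite{Efi20}, which assumes a vanishing condition on the powers of an ideal. We use multiplier ideals in place of powers, and an induction in the style of Goldman and Millson \cite{GM}.

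Two questions are left open. Theorem A uses all quasi-coherent complexes, and we do not know whether bounded coherent ones suffice. We also do not know whether almost finiteness of $\Lambda$ forces $y$ to be a rational singularity.

\section{Notation and conventions}

The field $k$ is algebraically closed, and its characteristic is arbitrary unless stated otherwise. We keep $X$, $Z$ and $I$ as in the first paragraph of the introduction, and write $i:Z\to X$ for the inclusion. Fix a locally closed embedding $X\subseteq\PP^m$ and put $P:=\bigoplus_{j=0}^m\cO_X(j)$. Note that $H^0(\cO_Z)=k$ and $H^0(\cO_Z(-1))=0$. An ideal $J\subseteq\cO_X$ is an \textbf{ideal of definition} if $I^n\subseteq J\subseteq I$ for some $n$. The subscheme it defines is a \textbf{thickening} of $Z$.

Gradings are cohomological. We write $D(X)$ for the unbounded derived category of quasi-coherent sheaves, $\cH^j$ for cohomology sheaves, and $D_Z(X)$ for the subcategory of complexes acyclic off $Z$. The subcategories $D^+_\coh(X)$, $D^-_\coh(X)$ and $D^b(X)$ consist of complexes with coherent cohomology and the indicated boundedness. The object $P$ is a compact generator of $D(X)$. We write $\thick$ and $\loc$ for the thick and localising subcategories generated by a class of objects, and $(-)^*$ for the $k$-linear dual. A complex of vector spaces is \textbf{cohomologically locally finite} if each cohomology group is finite-dimensional.

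Since $Z$ is closed in $\PP^m$, any $A\in D_Z(X)$ may be viewed as a complex on $\PP^m$. Beilinson's resolution of the diagonal \cite{Bei} gives a natural spectral sequence
\begin{equation}\label{beil}
E_1^{-j,q}=H^q(X,A(-j))\otimes\Omega^j_{\PP^m}(j)\ \Longrightarrow\ \cH^{q-j}(A),\qquad 0\leq j\leq m.
\end{equation}
It has $m+1$ columns, so it converges for unbounded $A$.

Suppose that $Z$ contracts. Taking the Stein factorisation and then an affine \'etale neighbourhood of $y$ gives a projective morphism $f:V\to\Spec R$ and a maximal ideal $\fm\subset R$. Here $R=H^0(\cO_V)$ is of finite type, the fibre over $\fm$ is supported on $Z$, and $f$ is an isomorphism elsewhere. The map $V\to X$ is \'etale and is an isomorphism over every thickening. We call $f$ a \textbf{local form} of the contraction. Pullback identifies $D_Z(X)$ with $D_Z(V)$, and preserves derived Homs between perfect complexes and objects of $D_Z(X)$.

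\section{Contractions from complexes}

This section contains the geometric part of the argument. We first put the criterion of Grauert and Artin into a convenient form, and then show how to verify it using a complex.

\subsection{Weakly generated sheaves}

\begin{defn}
A coherent sheaf is \textbf{weakly generated} if it has a finite filtration with globally generated quotients. A vector bundle is \textbf{unipotent} if it is an iterated extension of copies of the structure sheaf.
\end{defn}

Weakly generated sheaves are closed under quotients and extensions, and hence, by right exactness, under pullbacks and tensor products. Unipotent bundles are weakly generated, and are closed under duals and exterior powers. If a weakly generated sheaf has a nonzero map to a sheaf $F$, then $H^0(F)\neq0$: consider the first step of the filtration on which the map is nonzero.

We will use the following case of Artin's theorem \cite[1.15 and 3.1]{Art}. Let $R$ be a complete noetherian local $k$-algebra with residue field $k$, and let $V\to\Spec R$ be proper and an isomorphism over the punctured spectrum. If the completion of $V$ along its closed fibre is isomorphic to the completion $\hat X$ of $X$ along $Z$, then $Z$ contracts.

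\begin{lem}[Grauert, Artin]\label{GA}
Let $\fa\subseteq\cO_X$ be an ideal containing a power of $I$. If $(\fa/I\fa)(-1)$ is weakly generated, then $Z$ contracts.
\end{lem}

\begin{proof}
The map $(\fa/I\fa)(-1)\to\cO_Z(-1)$ is zero because the target has no sections. So $\fa$ is an ideal of definition. Let $L$ be the tautological line bundle on the projective scheme $\Proj\bigoplus_n\fa^n/\fa^{n+1}$. On every integral curve in this scheme, $L(-1)$ is a quotient of a weakly generated sheaf and so has a nonzero section. Hence $L(-1)$ is nef. Since $L(c)$ is ample for $c\gg0$, it follows that $L$ is ample. By Serre vanishing there is an $n_0\geq1$ such that
$$H^q\big((\fa^n/\fa^{n+1})(j)\big)=0\qquad\text{for }q>0,\ n\geq n_0,\ -m-1\leq j\leq0.$$
By Castelnuovo--Mumford regularity, $(\fa^{n_0}/\fa^{n_0+1})(j)$ is globally generated for $j=0,-1$. The vanishing of $H^1$ lets us lift generators to all orders. So $\fa^{n_0}\cO_{\hat X}$ and $\fa^{n_0}\cO_{\hat X}(-1)$ are each generated by finitely many global sections.

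Generators $t_1,\ldots,t_s$ of the first sheaf define a proper adic morphism $\hat X\to\Spf k[[t_1,\ldots,t_s]]$. By Grothendieck's existence theorem it is the completion of a projective morphism $V\to\Spec k[[t_1,\ldots,t_s]]$, and $(t_1,\ldots,t_s)\cO_V(-1)$ is globally generated. On a fibre over the punctured spectrum, $\cO(1)$ is ample and $\cO(-1)$ is globally generated, so the fibre is finite. The ring $R:=H^0(\cO_V)$ is complete and local because $Z$ is connected, and $V\to\Spec R$ is an isomorphism over the punctured spectrum. Now apply Artin's theorem.
\end{proof}

\subsection{Fitting ideals}

Let $T\subseteq X$ be a closed subscheme containing $Z$; we allow $T=X$.

\begin{defn}
A complex $K\in D^-_\coh(T)$ is \textbf{unipotent along $Z$} if each sheaf $\cV^j:=\cH^j(K\lot_{\cO_T}\cO_Z)$ is a unipotent bundle on $Z$.
\end{defn}

\begin{lem}\label{models}
Let $K$ be unipotent along $Z$ and fix $a\in\mathbb Z$. Near any point of $Z$, one can represent $K$ by a bounded above complex $K^\bullet$ of finite free modules with $d^j\equiv0\pmod I$ for $j\geq a-1$. Thus $K^j/IK^j=\cV^j$ for $j\geq a$. Two such models are locally related by a chain map representing the identity of $K$. In degrees $j\geq a$ this map reduces to the identity of $\cV^j$, and so is invertible near $Z$.
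\end{lem}

\begin{proof}
Take a free resolution on an affine neighbourhood of $x\in Z$. After shrinking and removing finitely many contractible summands, $d^j$ vanishes at $x$ for $j\geq a-1$. Modulo $I$ we have a bounded above complex of projectives with projective cohomology, so the images of its differentials are direct summands. Those which vanish at $x$ therefore vanish near $x$. The comparison map exists because the models are bounded above complexes of projectives.
\end{proof}

The next proposition drives both main theorems.

\begin{prop}\label{fitting}
Let $N\geq0$, and let $J\subseteq I^{N+1}$ be an ideal of definition with $J/IJ$ weakly generated. Let $T$ be the corresponding thickening. Suppose that $K\in D^-_\coh(T)$ is unipotent along $Z$, and that $\phi:K\to\cO_T(-1)$ is a morphism such that the image of $\cH^0(\phi)$ contains $I^N\cO_T(-1)$. Then $Z$ contracts.
\end{prop}

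\begin{proof}
We construct an ideal $\fa$ to which \ref{GA} applies. Let $r$ be the rank of $\cV^1$. Near a point of $Z$, choose a model as in \ref{models} with $a=0$, and represent $\phi$ by a chain map. We obtain a map
$$\psi=(d,\phi^0):K^0\longrightarrow K^1\oplus\cO_T(-1).$$
Lift $K^0$ and $K^1$ to free $\cO_X$-modules and $\psi$ to a matrix over $\cO_X$, keeping the same names. It has $r+1$ rows, the last of which is $\phi^0$. Write $\fd_l$ for the ideal of $l\times l$ minors, with $\fd_0=\cO_X$, and put
$$\fa_j:=\sum_{l\leq j}J^{r+1-l}\,\fd_l(\psi)\quad(0\leq j\leq r+1),\qquad\fa:=\fa_{r+1}.$$
By \ref{models}, different choices replace $\psi$ by a matrix
\begin{equation}\label{change}
\psi'\equiv\begin{pmatrix}g_1&0\\h&1\end{pmatrix}\psi\,g_0^{-1}\pmod J,\qquad g_0\equiv1,\ g_1\equiv1\pmod I,
\end{equation}
where $h$ comes from a homotopy between the two representatives of $\phi$. Changing $\psi$ modulo $J$ changes a $j\times j$ minor by an element of $\sum_{l<j}J^{j-l}\fd_l(\psi)$. So the ideals $\fa_j$ are independent of the choices. They contain $J^{r+1}$, and hence glue with the unit ideal on $X\setminus Z$ to give ideals on $X$.

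We first show that minors which omit the last row are negligible. Locally, $\fa$ is the zeroth Fitting ideal over $\cO_X$ of $\coker(\psi)\otimes\cO_T$. Similarly $\fb:=\sum_{l\leq r}J^{r-l}\fd_l(d)$ is the zeroth Fitting ideal of $\coker(d)\otimes\cO_T$. There is an exact sequence
$$0\to\coker\cH^0(\phi)\to\coker(\psi)\otimes\cO_T\to\coker(d)\otimes\cO_T\to0.$$
Its first term is cyclic and killed by $I^N$, so has Fitting ideal containing $I^N$. The Fitting ideal of an extension contains the product of those of the outer terms. Hence $I^N\fb\subseteq\fa$, and since $J\subseteq I^{N+1}$ we get $J\fb\subseteq I\fa$. As $\fd_{r+1}(d)=0$, this gives
\begin{equation}\label{negl}
J^{r+1-j}\,\fd_j(d)\subseteq I\fa\qquad\text{for }0\leq j\leq r+1.
\end{equation}
In particular $\fa_0\subseteq I\fa$.

For $1\leq j\leq r+1$, define locally
\begin{equation}\label{surj}
(J/IJ)^{\otimes(r+1-j)}\otimes{\textstyle\bigwedge^j}\cV^0\otimes{\textstyle\bigwedge^{j-1}}(\cV^1)^\vee\otimes\cO_Z(1)\longrightarrow\frac{\fa_j+I\fa}{\fa_{j-1}+I\fa}
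\end{equation}
by lifting all the factors and sending
$$x_1\otimes\cdots\otimes x_{r+1-j}\otimes w\otimes u\otimes s\ \longmapsto\ x_1\cdots x_{r+1-j}\,\big\langle u\wedge s,({\textstyle\bigwedge^j}\psi)(w)\big\rangle.$$
The lifts do not matter because the target is killed by $I$. The pairings which occur span the minors that use the last row, so the map is surjective by \eqref{negl}. Under \eqref{change}, such a pairing changes by an element of
$$I\,\fd_j(\psi)+\fd_j(d)+\sum_{l<j}J^{j-l}\fd_l(\psi).$$
The three terms account for $g_0$ and $g_1$, for $h$, and for the congruence modulo $J$ respectively. After multiplication by $J^{r+1-j}$ they all lie in $\fa_{j-1}+I\fa$, again by \eqref{negl}. So the maps \eqref{surj} glue to a global surjection.

The source of \eqref{surj} becomes weakly generated after twisting by $\cO(-1)$. The targets are the graded pieces of a filtration of $\fa/I\fa$. Hence $(\fa/I\fa)(-1)$ is weakly generated, and \ref{GA} applies.
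\end{proof}

\begin{rmk}
The ideal $\fa$ can lie much deeper than $J$, although the input is defined only on $T$. This is why no bound on the ranks of the $\cV^j$ is needed.
\end{rmk}

\section{The null category}

In this section we prove Theorem A. We use the hypothesis twice, first to find the ideal $J$ of \ref{fitting} and then to find the complex $K$.

\subsection{Cell complexes}

Let $T$ be a separated scheme of finite type over $k$. A \textbf{finite cell complex} on $T$ is an object built from $\cO_T$ by finitely many shifts and cones. For $F\in D(T)$, the evaluation map fits into a triangle
\begin{equation}\label{bous}
C_F\to F\to A_F\to,\qquad C_F:=\R\Gamma(F)\lot_{\R\Gamma(\cO_T)}\cO_T.
\end{equation}
The complex $A_F$ is null because $\cO_T$ is compact. A semifree resolution of $\R\Gamma(F)$ is the union of its finite semifree submodules, so $C_F$ is a filtered homotopy colimit of finite cell complexes.

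\begin{lem}\label{unip}
Suppose that $T$ is proper and $H^0(\cO_T)=k$.
\begin{enumerate}
\item The cohomology sheaves of a finite cell complex are unipotent bundles.
\item Each $\cH^j(C_F)$ is either zero or contains a copy of $\cO_T$.
\end{enumerate}
\end{lem}

\begin{proof}
The iterated self-extensions of an object with endomorphism ring $k$ are closed under kernels, cokernels and extensions \cite[1.2]{Rin}. This gives (1) by the long exact sequence. Hence $\cH^j(C_F)$ is a filtered colimit of unipotent bundles $U_\alpha$. For fixed $\alpha$, the kernels of the maps $U_\alpha\to U_\beta$ stabilise, so the image of $U_\alpha$ in the colimit is unipotent. If it is nonzero then it contains $\cO_T$.
\end{proof}

\begin{defn}
Say that the null category has \textbf{thickness at most $N$} if $I^N\cH^j(A)=0$ for every $j$ and every null $A\in D_Z(X)$.
\end{defn}

By pushing forward, such a bound applies to null complexes on any thickening.

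\begin{prop}\label{nefideal}
If the null category has thickness at most $N$, then there is an ideal of definition $J_0$ with $J_0/IJ_0$ weakly generated.
\end{prop}

\begin{proof}
We claim that any thickening $T$ with $H^0(\cO_T)=k$ satisfies $I^{2N+1}\cO_T=0$. We may assume that $I^N\cO_T\neq0$. Put $F:=\cO_T/I^{N+1}\cO_T$, so that $I^NF\neq0$ by Nakayama's lemma. The triangle \eqref{bous} on $T$ gives an exact sequence
$$\cH^{-1}(A_F)\to\cH^0(C_F)\to F\to\cH^0(A_F)$$
whose outer terms are killed by $I^N$. Hence $\cH^0(C_F)$ is nonzero and is killed by $I^{2N+1}$. It contains $\cO_T$ by \ref{unip}, which proves the claim.

Now let $T_0$ be the thickening defined by $I^{2N+2}$, and let $T_{j+1}\subseteq T_j$ be cut out by the nilpotent elements of $H^0(\cO_{T_j})$. Each $T_j$ contains $Z$, and the chain stabilises at a thickening $T$. The finite-dimensional algebra $H^0(\cO_T)$ is local and reduced, so it is $k$. Let $J_0$ be the ideal of $T$. By construction $J_0/I^{2N+2}$ is weakly generated. By the claim $I^{2N+2}\subseteq IJ_0$, so $J_0/IJ_0$ is a quotient of it.
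\end{proof}

\subsection{The contraction criterion}

\begin{thm}\label{mainA}
The subscheme $Z$ contracts if and only if the null category has thickness at most $N$ for some $N$.
\end{thm}

\begin{proof}
Suppose that the thickness is at most $N$. Take $J_0$ as in \ref{nefideal} and put $J:=J_0^{N+1}$. Then $J\subseteq I^{N+1}$, and $J/IJ$ is weakly generated since it is a quotient of a tensor power of $J_0/IJ_0$. Let $T$ be the thickening defined by $J$, and form \eqref{bous} for $F=\cO_T(-1)$. The image of $\cH^0(C_F)\to F$ contains $I^NF$. Because $F$ is noetherian, this image is already attained by a finite cell complex $K\to C_F$. The derived restriction of $K$ to $Z$ is a finite cell complex on $Z$, so $K$ is unipotent along $Z$ by \ref{unip}. Hence $Z$ contracts by \ref{fitting}.

Conversely, let $f:V\to\Spec R$ be a local form of a contraction, and form the triangle $C_P\to P\to A_P$ on $V$. Let $t\in\fm$. The open set $V_t$ is affine and $\R\Gamma(V_t,A_P)\simeq\R\Gamma(V,A_P)[1/t]\simeq0$, so $A_P$ vanishes on $V_t$. Since $P$ is compact, some power $t^a$ kills the map $P\to A_P$. Thus $t^a:P\to P$ factors through $C_P$.

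Let $A\in D_Z(V)$ be null. Then $\R\Hom(C_P,A)\simeq0$, so $t^a$ kills $H^q(A(-j))$ for all $q$ and $0\leq j\leq m$. By \eqref{beil}, the element $t^{a(m+1)}$ kills every $\cH^q(A)$. This exponent does not depend on $A$. Let $t$ run through finitely many generators of $\fm$. The resulting powers generate an ideal of $\cO_V$ containing some $I^N$.
\end{proof}

\begin{rmk}
For a thickening $T$, let $B_T:=\R\End_T(P|_T)$ and let $e$ be the idempotent of the summand $\cO_T$. Under $D(T)\simeq D(B_T)$, the null complexes are the modules on which $e$ acts as zero in cohomology. These are the modules over the derived quotient of $B_T$ by $e$ \cite{BCL}; compare \cite[\S6.3]{Boo}. These quotients play the part of derived contraction algebras, and they are defined before any contraction is known to exist.
\end{rmk}

\section{The derived deformation algebra}

From now on, $X$ is smooth and connected of dimension $n$, the subscheme $Z$ is not all of $X$, and $\R\Gamma(\cO_Z)\simeq k$. We translate almost finiteness of $\Lambda$ into the coherence of a projection functor, and then prove the two halves of Theorem B.

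\subsection{Koszul duals and projections}

Recall that $\cN\subseteq D^b(X)$ is the thick subcategory generated by the $i_*A$ with $A\in D^b(Z)$ null. For any $F\in D^b(Z)$, the cone of
\begin{equation}\label{eval}
\R\Gamma(F)\otimes\cO_Z\to F
\end{equation}
is null, and it is $F$ itself when $F$ is null. The category $D^b(Z)$ has a classical generator \cite[7.38]{Rou}. Applying this construction to it shows that $\cN=\thick(G)$ for some $G$. Define $E$, $M$ and $\Lambda$ as in the introduction, using any such $G$ and the generator $P$ of \S2.

Since $X$ is smooth, $G$ is compact. The inclusion $\loc(\cN)\subseteq D(X)$ has a right adjoint
$$\rho F=\R\Hom(G,F)\lot_EG.$$
The complex $\rho F$ is null and supported on $Z$. The cone of $\rho F\to F$ lies in $\cN^\perp$, the category of $Q$ with $\R\Hom(G,Q)\simeq0$. Write $\D:=\R\mathcal{H}om(-,\omega_X[n])$ for Grothendieck duality. It exchanges $D^+_\coh(X)$ and $D^-_\coh(X)$. It also preserves $\cN$, since duality on $Z$ preserves null complexes.

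\begin{lem}\label{coherent}\hfill
\begin{enumerate}
\item An object $A\in D_Z(X)$ lies in $D^+_\coh(X)$ if and only if $\R\Hom(P,A)$ is cohomologically locally finite and bounded below.
\item The dga $\Lambda$ is almost finite if and only if $\rho F\in D^+_\coh(X)$ for every $F\in D^b(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), one direction holds because $Z$ is proper, and the other follows from \eqref{beil}. For (2), put $F_0:=P\otimes\omega_X[n]$. Serre duality identifies $\R\Hom(G,F_0)$ with $M^*$ as an $E$-module. Hence $\R\Hom(P,\rho F_0)\simeq M^*\lot_EM$, and the linear dual of this complex is $\Lambda$. By (1), $\Lambda$ is almost finite if and only if $\rho F_0\in D^+_\coh(X)$. Finally, $\thick(F_0)=D^b(X)$.
\end{proof}

The condition in (1) is unchanged if $P$ is replaced by another classical generator. So almost finiteness depends on neither $G$ nor $P$.

\subsection{Finiteness implies contractibility}

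\begin{lem}\label{approx}
Suppose that $\Lambda$ is almost finite. For every $F\in D^b(X)$ there is a triangle $K_F\to F\to U_F\to$ in $D^-_\coh(X)$, with $K_F$ unipotent along $Z$ and $U_F$ supported on $Z$. If $F$ is the skyscraper sheaf at a point of $Z$, then $K_F\not\simeq0$.
\end{lem}

\begin{proof}
Let $Q$ be the cone of $\rho\D F\to\D F$. By \ref{coherent} it lies in $D^+_\coh(X)$. Put $K_F:=\D Q$ and $U_F:=\D\rho\D F$. If $F$ is a skyscraper sheaf then $\D F$ is not null, so $Q\not\simeq0$.

Let $p:Z\to\Spec k$ be the structure map and put $W:=\R p_*i^!Q$. Consider the unit
$$i^!Q\to p^!W\simeq\omega_Z^\bullet\otimes W.$$
It induces an isomorphism on $\R\Hom(\cO_Z,-)$, because $\R\Gamma(\omega_Z^\bullet)\simeq k$. Neither side receives a nonzero map from a null object of $D^b(Z)$. By \eqref{eval}, its cone receives no nonzero map from any shift of a coherent sheaf. The cone lies in $D^+_\coh(Z)$, so it is zero. Applying duality on $Z$ gives $K_F\lot\cO_Z\simeq\cO_Z\otimes W^*$, whose cohomology sheaves are trivial bundles.
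\end{proof}

\begin{thm}\label{suff}
If $\Lambda$ is almost finite then $Z$ contracts.
\end{thm}

\begin{proof}
Applying \ref{approx} to a skyscraper sheaf gives a nonzero $K\in D^-_\coh(X)$ which is supported on $Z$ and unipotent along $Z$. Let $s$ be maximal with $\cV^s\neq0$, and take local models as in \ref{models} with $a=s-1$. Their last differential $K^{s-1}\to K^s$ is zero modulo $I$ and surjective off $Z$. Its entries therefore generate an ideal of definition $J_0$, independent of the model. Since changes of model are the identity modulo $I$, taking entries defines a global surjection
$$\cV^{s-1}\otimes(\cV^s)^\vee\to J_0/IJ_0.$$
So $J_0/IJ_0$ is weakly generated.

Now apply \ref{approx} to $F=\cO_X(-1)$. The coherent sheaf $\cH^0(U_F)$ is killed by some $I^N$, so the image of $\cH^0(K_F)\to F$ contains $I^NF$. Let $T$ be the thickening defined by $J:=J_0^{N+1}$. Then $K_F\lot\cO_T\to\cO_T(-1)$ satisfies the hypotheses of \ref{fitting}.
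\end{proof}

\subsection{Contractibility implies finiteness}

In this part, $k$ has characteristic zero and $\Delta$ is an effective $\mathbb Q$-divisor such that $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is nef on $Z$. We assume that $Z$ contracts, and fix a local form $f:V\to\Spec R$ with $V$ connected. The morphism $f$ provides a coherent projection onto all null complexes. The difficulty is that $\cN$ is generated only by null complexes on $Z$, and we must show that this projection lands in $\loc(\cN)$.

\begin{lem}\label{chain}
There is a strictly decreasing chain of ideals $\cO_V=\cJ_0\supset\cJ_1\supset\cdots$, cofinal with the powers of $I$, such that $I\cJ_j\subseteq\cJ_{j+1}$ and $H^{>0}(V,\cJ_j)=0$ for all $j$.
\end{lem}

\begin{proof}
Take a log resolution $\mu:\tilde V\to V$ of $\Delta$ and $\fm\cO_V$, with $\fm\cO_{\tilde V}=\cO(-D)$. For rational $c\geq0$ consider the multiplier ideal
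$$\cJ(c):=\mu_*\cO\big(K_{\tilde V}+\lceil-\mu^*(K_V+\Delta)-cD\rceil\big).$$
We have $\cJ(0)=\cO_V$ because the pair is klt. The divisor being rounded is nef over both $V$ and $\Spec R$, and is relatively big since both maps are birational. Relative Kawamata--Viehweg vanishing \cite[1-2-3]{KMM} for the two maps gives $H^{>0}(V,\cJ(c))=0$. Let $\cJ_j$ be the distinct values of $\cJ(c)$. At each jump, the rounded divisor drops by a reduced divisor lying over $Z$, so $I\cJ_j\subseteq\cJ_{j+1}$. Skoda's theorem \cite[9.6.21]{Laz} gives $\cJ(c)\subseteq\fm^{c-n+1}\cO_V$ for integers $c\geq n$, and hence cofinality.
\end{proof}

Put $\fb_j:=H^0(\cJ_j)\subseteq R$, $\cG_j:=\cJ_j/\cJ_{j+1}$ and $H_j:=\fb_j/\fb_{j+1}$. Then $\cG_j$ is an $\cO_Z$-module, and
$$\R\Gamma(\cO_V)\simeq R,\qquad\R\Gamma(\cO_V/\cJ_j)\simeq R/\fb_j,\qquad\R\Gamma(\cG_j)\simeq H_j.$$
We have $\fb_1=\fm$, and the $\fb_j$ are cofinal with the powers of $\fm$ by the theorem on formal functions.

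Since $V$ is smooth, acyclic complexes of injective quasi-coherent sheaves are contractible. So we may identify $D_Z(V)$ with the homotopy category of complexes of injectives supported on $Z$. Let $Q\in\cN^\perp$ be such a complex, and put $W:=H^*\Hom(\cO_Z,Q)$. By \eqref{eval}, for coherent $\cO_Z$-modules $F$ there is a natural isomorphism of graded vector spaces
\begin{equation}\label{homQ}
H^*\Hom(F,Q)\cong\Hom_k(H^*(F),W).
\end{equation}
The complex of $R$-modules $\Gamma(Q)$ is the union of the subcomplexes $Q_j:=\Hom(\cO_V/\cJ_j,Q)$, and $Q_{j+1}/Q_j=\Hom(\cG_j,Q)$. By \eqref{homQ} we have $H^*(Q_1)=W$.

\begin{lem}\label{injmodel}
Let $Y^q$ be the injective hull over $R$ of the $R/\fm$-module $W^q$. There are a differential on $Y:=\bigoplus_qY^q$, vanishing on its socle $W$, and an $R$-linear chain map $\theta:\Gamma(Q)\to Y$ whose restriction $Q_1\to W$ induces the identity on cohomology.
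\end{lem}

\begin{proof}
Let $Y_j\subseteq Y$ be the part killed by $\fb_j$. Its terms are injective over $R/\fb_j$, and multiplication identifies $Y_{j+1}/Y_j$ with $\Hom_k(H_j,W)$. We construct compatible differentials on the $Y_j$ and chain maps $\theta_j:Q_j\to Y_j$. To begin, $Q_1$ is a complex of vector spaces, and we let $\theta_1$ be a projection onto its cohomology.

Given $\theta_j$, push out $Q_{j+1}$ along it to get an exact sequence of complexes
$$0\to Y_j\to Y'\to\Hom(\cG_j,Q)\to0$$
over $R/\fb_{j+1}$. Multiplication by an element of $\fb_j$ kills $Y_j$ and sends $Y'$ into the socle $W$ of $Y_j$. So it defines a chain map
$$\sigma:\Hom(\cG_j,Q)\to\Hom_k(H_j,W).$$

We claim that $\sigma$ is a quasi-isomorphism. Let $Z'$ be defined by $I+\cJ_j$. It is connected since $R/\fb_j$ is local, so $B:=H^0(\cO_{Z'})$ is an Artinian local algebra. Let $b_1,\ldots,b_l$ be a basis of its maximal ideal. Every $h\in H_j$ is killed by $I+\cJ_j$, because $\fb_j\cO_V\subseteq I\cap\cJ_j$ and $I\cJ_j\subseteq\cJ_{j+1}$. Thus $H_j=\Hom(\cO_{Z'},\cG_j)$ is a $B$-module. The subcomplex $\Hom(\cO_{Z'},Q)\subseteq Q_j$ is killed by $\fm$, so $\theta_j$ restricts to a chain map $\nu:\Hom(\cO_{Z'},Q)\to W$. By definition,
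$$\sigma(x)(h)=\nu(x\circ h).$$
Now pass to cohomology using \eqref{homQ}. If $x$ has class $\xi\in\Hom_k(H_j,W)$, then the class of $x\circ h$ vanishes on $H^{>0}(\cO_{Z'})$ and sends $b\in B$ to $\xi(bh)$. The maps $\eta:B\to W$ which kill the $b_a$ come from $Q_1$, and $\nu$ sends them to $\eta(1)$. Hence for general $\eta$ we have $\nu(\eta)=\eta(1)+\sum_a\nu_a(\eta(b_a))$, for some graded endomorphisms $\nu_a$ of $W$. So $\sigma$ induces the map
$$\xi\longmapsto\xi+\sum_a\nu_a\circ\xi\circ b_a.$$
This is the identity plus a nilpotent operator, which proves the claim.

The target of $\sigma$ has zero differential. So $\sigma$ is surjective, and its kernel $L$ is a contractible complex of $R/\fm$-modules. The preimage of $L$ in $Y'$ is killed by $\fb_j$, and is thus an extension of $L$ by $Y_j$ over $R/\fb_j$. This extension splits termwise by injectivity, and therefore splits as an extension of complexes because $L$ is contractible. Choose a splitting $L\subseteq Y'$. The inclusion $Y_j\subseteq Y$ extends to a map of graded modules $Y'/L\to Y_{j+1}$. It is an isomorphism, since on both sides multiplication identifies the quotient by $Y_j$ with $\Hom_k(H_j,W)$. Transport the differential to $Y_{j+1}$, and let $\theta_{j+1}$ be the composite $Q_{j+1}\to Y'/L\cong Y_{j+1}$.
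\end{proof}

\begin{prop}\label{generation}
Every bounded below null complex $A\in D_Z(V)$ lies in $\loc(\cN)$.
\end{prop}

\begin{proof}
Let $Q$ be the cone of $\rho A\to A$. It suffices to show that $\Hom(A,Q)=0$, since $A$ is then a summand of $\rho A$. Take $\theta:\Gamma(Q)\to Y$ as in \ref{injmodel}. Consider the functor on $D_Z(V)$ which sends a complex of injectives $F$ to the group of homotopy classes of $R$-linear chain maps $\Gamma(F)\to Y$. It is cohomological and takes sums to products. By Brown representability \cite[3.1]{Nee96} it is represented by some $Q'\in D_Z(V)$, and $\theta$ gives a map $Q\to Q'$.

A map from a bounded below acyclic complex to a complex of injectives is null-homotopic. So $Q'$ receives no nonzero map from a bounded below null complex. In particular $\Hom(A,Q')=0$ and $Q'\in\cN^\perp$. For the same reason, if $S:=\cO_V/\cJ_1$ then $\R\Gamma(S)\simeq k$ gives
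$$\Hom(S,Q'[q])=H^q\Hom_R(k,Y)=W^q.$$
The map $\Hom(S,Q[q])\to W^q$ is induced by $\theta|_{Q_1}$, so it is bijective. The cone $Q''$ of $Q\to Q'$ therefore lies in $\cN^\perp$ and satisfies $\R\Hom(S,Q'')\simeq0$. By \eqref{homQ}, applied to $Q''$, it is right orthogonal to all shifts of coherent $\cO_Z$-modules. These generate $D_Z(V)$, so $Q\simeq Q'$.
\end{proof}

\begin{thm}\label{mainB}
Suppose that $k$ has characteristic zero, and that $(X,\Delta)$ is a klt pair with $-(K_X+\Delta)$ nef on $Z$. Then $Z$ contracts if and only if $\Lambda$ is almost finite.
\end{thm}

\begin{proof}
One direction is \ref{suff}. Suppose that $Z$ contracts and let $F\in D^b(X)$. We may compute $\rho F$ after pulling back to $V$. Form the triangle
$$A\to F\to f^!\R f_*F\to.$$
The complex $A$ lies in $D^+_\coh(V)$ and is supported on $Z$. It is null, because $\R f_*\cO_V\simeq R$ implies $\R f_*f^!\simeq\mathrm{id}$. So $A\in\loc(\cN)$ by \ref{generation}. The third term lies in $\cN^\perp$ by adjunction. Hence $\rho F\simeq A$, and we conclude by \ref{coherent}.
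\end{proof}

\section{Multi-pointed deformations}

We keep the hypotheses from the start of \S5, and suppose in addition that $\cN$ is generated by a simple-minded collection $S_1,\ldots,S_r$. We show that almost finiteness of $\Lambda$ is then a property of the classical deformation algebra.

\subsection{The classical deformation algebra}

Take $G=\bigoplus_aS_a$ and put $\ell:=k^r$. The cohomology of $E$ is finite-dimensional, vanishes in negative degrees, and equals $\ell$ in degree zero. A strictly unital minimal $A_\infty$ model of $E$ over $\ell$ is therefore augmented, for degree reasons. Let $C$ be its bar construction, which is a conilpotent dg coalgebra in nonnegative degrees. We replace $E$ by the quasi-isomorphic augmented dga $\Omega C$, and write $\tau:C\to E$ for the universal twisting cochain. Then $\ell\lot_E\ell\simeq C$, and the Koszul dual $E^!:=C^*$ is connective.

\begin{defn}
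The \textbf{multi-pointed deformation algebra} of the collection is $A_{\mathrm{def}}:=H^0(E^!)$.
\end{defn}

This is the usual algebra of noncommutative deformation theory; see \cite{Seg,Kaw} and \cite[\S\S4.2, 8]{Boo}. It is the completed tensor algebra over $\ell$ on $\Ext^1(G,G)^*$, modulo the closed ideal of relations dual to the $A_\infty$ products with values in $\Ext^2(G,G)$.

\begin{lem}\label{barfinite}
For $A\in D(X)$ put $\lambda(A):=\R\Hom(G,A)\lot_E\ell$. If $A$ lies in both $\loc(\cN)$ and $D^+_\coh(X)$, then $\lambda(A)$ is cohomologically locally finite.
\end{lem}

\begin{proof}
The twisted tensor product $L:=\R\Hom(G,A)\otimes_\tau C$ is a dg $C$-comodule computing $\lambda(A)$, and $A\simeq L\otimes_\tau G$. Fix $j$, and choose $b$ with $\cH^{>b}(G)=0$. The truncation $\tau_{\leq j+1+b}A$ is perfect. So its map to $A\in\loc(\cN)$ factors through some $A'\in\cN$ \cite[2.3]{Nee92}. The complex $\lambda(A')$ has finite-dimensional cohomology since $\lambda(G)\simeq\ell$. We show that $H^j\lambda(A')\to H^j\lambda(A)$ is surjective.

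Since $C$ lies in nonnegative degrees, a cocycle in $L^j$ is contained in a finite-dimensional dg subcomodule $L'$ concentrated in degrees $\leq j+1$. By conilpotence, $L'\otimes_\tau G$ is an iterated extension of objects $S_a[-q]$ with $q\leq j+1$. Its map to $A$ therefore factors through $\tau_{\leq j+1+b}A$, and hence through $A'$. Applying $\lambda$ shows that the inclusion $L'\to L$ factors through $\lambda(A')$ on cohomology.
\end{proof}

\begin{prop}\label{classical}
The dga $\Lambda$ is almost finite if and only if $A_{\mathrm{def}}$ is finite-dimensional.
\end{prop}

\begin{proof}
Suppose that $\Lambda$ is almost finite. The objects $\D S_a$ also form a simple-minded collection generating $\cN$, with endomorphism dga $E^{\mathrm{op}}$. Apply \ref{barfinite} to this collection and to $A=\rho\D P$, which lies in $D^+_\coh(X)$ by \ref{coherent}. Since $\R\Hom(\D G,\rho\D P)\simeq M$, we find that $\ell\lot_EM$ is cohomologically locally finite. It is bounded below because $C$ and $M$ are. But $\ell\lot_EM\simeq\R\Hom(P,\ell\lot_EG)$, so $\ell\lot_EG\in D^+_\coh(X)$ by \ref{coherent}. A second application of \ref{barfinite} shows that $\lambda(\ell\lot_EG)\simeq C$ is cohomologically locally finite. In particular $A_{\mathrm{def}}=H^0(C)^*$ is finite-dimensional.

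Conversely, suppose that $A_{\mathrm{def}}$ is finite-dimensional, so that its augmentation ideal is nilpotent. We first show that $E^!$ is cohomologically locally finite, by an argument which appears in \cite[\S2]{KY}. The augmentation ideal of $E^!$ is a free graded module on finitely many generators. Ordering these by degree shows that it is semifree, so $\ell$ is a perfect $E^!$-module. If $\tau_{\geq-j}E^!$ has finite-dimensional cohomology, then it lies in $\thick(\ell)$ and is perfect. Hence $\tau_{<-j}E^!$ is perfect, and $H^{-j-1}(E^!)$ is finitely generated over $A_{\mathrm{def}}$. By induction $E^!$, and so also $C$, is cohomologically locally finite.

On a minimal $A_\infty$ model of $M$, every operation of the augmentation ideal strictly raises degree. Filtering by degree gives $M\in\thick(\ell)$, and likewise for $M^*$. Thus $M^*\lot_EM$ is built from finitely many shifts of summands of $C$. It is therefore cohomologically locally finite and bounded below, and its dual $\Lambda$ is almost finite.
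\end{proof}

\begin{cor}\label{mainC}
If $A_{\mathrm{def}}$ is finite-dimensional then $Z$ contracts. The converse holds if $k$ has characteristic zero and there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef on $Z$.
\end{cor}

\begin{proof}
This follows from \ref{classical}, \ref{suff} and \ref{mainB}.
\end{proof}

\subsection{Examples}

\begin{ex}
Let $Z$ be a curve with $H^1(\cO_Z)=0$. Its components $C_j$ are smooth rational curves. The cohomology sheaves of a null complex on $Z$ are null, and a coherent null sheaf is an iterated extension of the $\cO_{C_j}(-1)$; see \cite[3.5.7]{VdB}, applied to $Z\to\Spec k$. So these sheaves form a simple-minded collection generating $\cN$, and $A_{\mathrm{def}}$ is the algebra of \cite{DW19,BW}.
\end{ex}

\begin{ex}
Let $Z\cong\PP^e$, with normal bundle $N_Z$, and twist by the hyperplane class of $\PP^e$. The objects $S_a:=\cO_{\PP^e}(-a)[a-1]$ for $1\leq a\leq e$ generate $\cN$. There is a spectral sequence
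$$H^p\big(\PP^e,({\textstyle\bigwedge^q}N_Z)(a-b)\big)\ \Longrightarrow\ \Ext_X^{p+q+a-b}(S_a,S_b).$$
So the collection is simple-minded provided that $H^p((\bigwedge^qN_Z)(-c))=0$ whenever $1\leq c<e$ and $p+q\leq c$. For $e=2$ this says only that $H^0(N_Z(-1))=0$. Hence a plane with $H^0(N_Z(-1))=0$ in a smooth complex quasi-projective variety with trivial canonical bundle contracts if and only if the two-pointed deformation algebra of $\cO_{\PP^2}(-1)$ and $\cO_{\PP^2}(-2)[1]$ is finite-dimensional. If $H^0(N_Z(-1))\neq0$ then these objects are not simple-minded, but \ref{mainB} still applies.
\end{ex}

\begin{thebibliography}{KMM87}

\bibitem[Art70]{Art} M. Artin, \emph{Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. 91 (1970), 88--135.

\bibitem[BB20]{BB} A. Bodzenta and A. Bondal, \emph{Categorifying non-commutative deformations}, arXiv:2004.03084.

\bibitem[BCL18]{BCL} C. Braun, J. Chuang and A. Lazarev, \emph{Derived localisation of algebras and modules}, Adv. Math. 328 (2018).

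\bibitem[Bei78]{Bei} A. A. Beilinson, \emph{Coherent sheaves on $\PP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).

\bibitem[Boo22]{Boo} M. Booth, \emph{The derived deformation theory of a point}, Math. Z. 300 (2022).

\bibitem[Boo26]{Boo26} M. Booth, \emph{On the classification of threefold flops}, arXiv:2610.24864.

\bibitem[Bri02]{Bri} T. Bridgeland, \emph{Flops and derived categories}, Invent. Math. 147 (2002).

\bibitem[BW23]{BW} G. Brown and M. Wemyss, \emph{Derived deformation theory of crepant curves}, arXiv:2310.06133.

\bibitem[DW16]{DW16} W. Donovan and M. Wemyss, \emph{Noncommutative deformations and flops}, Duke Math. J. 165 (2016).

\bibitem[DW19a]{DW19} W. Donovan and M. Wemyss, \emph{Contractions and deformations}, Amer. J. Math. 141 (2019), 563--592.

\bibitem[DW19b]{DWenh} W. Donovan and M. Wemyss, \emph{Noncommutative enhancements of contractions}, Adv. Math. 344 (2019).

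\bibitem[Efi10]{Efi10} A. I. Efimov, \emph{Formal completion of a category along a subcategory}, arXiv:1006.4721.

\bibitem[Efi20]{Efi20} A. I. Efimov, \emph{Homotopy finiteness of some DG categories from algebraic geometry}, J. Eur. Math. Soc. 22 (2020).

\bibitem[ELO10]{ELO} A. I. Efimov, V. A. Lunts and D. O. Orlov, \emph{Deformation theory of objects in homotopy and derived categories II}, Adv. Math. 224 (2010).

\bibitem[GM88]{GM} W. M. Goldman and J. J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem[Gra62]{Gra} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962).

\bibitem[HK24]{HK} Z. Hua and B. Keller, \emph{Cluster categories and rational curves}, Geom. Topol. 28 (2024), 2569--2634.

\bibitem[Jim92]{Jim} J. Jim\'enez, \emph{Contraction of nonsingular curves}, Duke Math. J. 65 (1992).

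\bibitem[Kaw18]{Kaw} Y. Kawamata, \emph{On multi-pointed non-commutative deformations and Calabi--Yau threefolds}, Compos. Math. 154 (2018).

\bibitem[KMM87]{KMM} Y. Kawamata, K. Matsuda and K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[KY16]{KY} M. Kalck and D. Yang, \emph{Relative singularity categories I: Auslander resolutions}, Adv. Math. 301 (2016).

\bibitem[Lau81]{Lau} H. B. Laufer, \emph{On $\mathbb{CP}^1$ as an exceptional set}, in Recent developments in several complex variables, Ann. of Math. Stud. 100, 1981.

\bibitem[Laz04]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Nee92]{Nee92} A. Neeman, \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

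\bibitem[Nee96]{Nee96} A. Neeman, \emph{The Grothendieck duality theorem via Bousfield's techniques and Brown representability}, J. Amer. Math. Soc. 9 (1996).

\bibitem[Rin76]{Rin} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).

\bibitem[Rou08]{Rou} R. Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory 1 (2008).

\bibitem[Seg08]{Seg} E. Segal, \emph{The $A_\infty$ deformation theory of a point and the derived categories of local Calabi--Yaus}, J. Algebra 320 (2008).

\bibitem[VdB04]{VdB} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).

\bibitem[Wem26]{Wem} M. Wemyss, \emph{The taming of 3-fold flops}, arXiv:2610.31079.

\end{thebibliography}

\end{document}
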